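\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Hoop Conjecture With Suboptimal Constant]{Proof of the Necessity Part of the Hoop Conjecture With Suboptimal Constant for General Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thorne's hoop conjecture predicts that a black hole can only be present in a region whose circumference in every direction is at most of the order of the mass. We prove this for $3$-dimensional asymptotically flat initial data sets satisfying the dominant energy condition, with no assumption of symmetry. Namely, any weakly trapped boundary, which may have both future and past trapped components, is enclosed by embedded spheres whose intrinsic diameters are bounded by a universal multiple of the ADM energy. The proof adapts the method by which Allen-Bryden-Kazaras-Khuri obtained a Penrose inequality with universal constant. Here it yields an isoperimetric inequality on the Jang graph, and this in turn confines a surface of prescribed mean curvature. For time symmetric data with a connected horizon, we obtain a constant that is within a factor of $\sqrt3$ of Thorne's value.
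\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

In order to describe the outcome of nonspherical gravitational collapse, Thorne \cite{Thorne} conjectured that a horizon forms when, and only when, a mass $m$ is compacted into a region whose circumference $\mathcal{C}$ in every direction satisfies
\begin{equation}\label{hoop}
\mathcal{C}\lesssim 4\pi m .
\end{equation}
This paper concerns the `only when' part, which says that a black hole cannot be long compared with the mass. We work with initial data sets $(M,g,k)$. Here $M$ is a connected orientable $3$-manifold with compact nonempty boundary, $g$ is a complete Riemannian metric, and $k$ is a symmetric 2-tensor, all of them smooth. The energy and momentum densities are defined by
\begin{equation}
16\pi\mu=R_g+(\Tr_g k)^2-|k|_g^2,\qquad 8\pi J=\dv_g\left(k-(\Tr_g k)g\right),
\end{equation}
and the \textit{dominant energy condition} is the inequality $\mu\geq|J|_g$. We call the data \textit{asymptotically flat} if the complement of a compact set is diffeomorphic to the exterior of a ball in $\R^3$, and in these coordinates
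\begin{equation}\label{af}
g-\delta=O(r^{-q}),\qquad k=O(r^{-1-q}),\qquad \mu,J=O(r^{-2-2q}),\qquad \Tr_g k=O(r^{-1-2q})
\end{equation}
for some $q>\frac12$, where $r=|x|$. Throughout, such estimates are understood to improve by one power of $r$ with each derivative. The condition on $\Tr_g k$ is the usual one for the Jang equation. The ADM energy is
\begin{equation}
E=\lim_{r\to\infty}\frac{1}{16\pi}\int_{S_r}\sum_{i,j}(g_{ij,i}-g_{ii,j})\nu^j\,dA ,
\end{equation}
and it agrees with the ADM mass $m$ when the linear momentum vanishes.

The presence of a black hole is encoded in the boundary. Let $\nu$ be the unit normal of $\partial M$ pointing into $M$, let $H=\dv_{\partial M}\nu$, and set $\theta_\pm=H\pm\Tr_{\partial M}k$. We say that $\partial M$ is \textit{weakly trapped} if on each component either $\theta_+\leq0$ or $\theta_-\leq 0$. The main example is the region outside an apparent horizon, made up of marginally outer and marginally inner trapped surfaces. Additional asymptotically flat ends may be accommodated by cutting them off along large coordinate spheres. A closed surface in the interior of $M$ \textit{encloses} $\partial M$ if it meets every path from $\partial M$ to infinity.

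Thorne did not give a definition of circumference, and several have been proposed \cite{Flanagan,Senovilla,Gibbons}. Gibbons \cite{Gibbons} suggested measuring the horizon itself by its Birkhoff invariant, which is the length of the shortest loop that can be slipped over it, and comparing with the ADM mass. His inequality was disproved by Mantoulidis-Schoen \cite{MS}. They showed that every metric of positive curvature on $S^2$, of area $A$, occurs on the outermost horizon of time symmetric data with mass arbitrarily close to $\sqrt{A/16\pi}$. Taking thin ellipsoids, one sees that the intrinsic diameter of a horizon admits no bound at all in terms of the mass. In these examples the horizon lies at the bottom of a long throat, whose mouth is a round sphere of radius about $2m$. Thus, as in Thorne's wording, the conjecture has to be about a \textit{region} containing the black hole. We will measure such a region by the intrinsic diameter and area of its boundary spheres. Together these control the length of a hoop in every direction, see Corollary \ref{c:hoop}.

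Evidence for the necessity of \eqref{hoop} has come from spherical symmetry \cite{BMO}, from special classes of conformally flat data \cite{Malec,Flanagan}, from collapsing null shells \cite{Tod}, and from numerical studies of spindles \cite{NST}. The general theorems of Schoen-Yau \cite{SY83} and Hirsch-Kazaras-Khuri-Zhang \cite{HKKZ} address the opposite implication. What is known about the size of general black holes comes from the Penrose inequality. This was proved for $k=0$ by Huisken-Ilmanen \cite{HI} and Bray \cite{Bray}, and for general $k$ with a universal constant by Allen-Bryden-Kazaras-Khuri \cite{ABKK} (see Ng \cite{Ng} for the charged case). The sharp form has been announced in \cite{OpenAI}. These results bound an enclosing \textit{area}, and therefore do not exclude a long thin black hole. To our knowledge, no bound for an enclosing diameter has been obtained for general data, even when $k=0$. Our main result supplies one.

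\begin{theorem}\label{t:main}
Let $(M,g,k)$ be an asymptotically flat initial data set with weakly trapped boundary, satisfying the dominant energy condition. Then $\partial M$ is enclosed by a finite union of disjoint smooth embedded 2-spheres $S_j$, each of which satisfies
\begin{equation}
\diam(S_j)\leq 10^7E,\qquad\qquad |S_j|\leq (10^7E)^2 .
\end{equation}
Here the diameter and area are those of the metric induced by $g$. The region outside of the spheres is diffeomorphic to the complement of finitely many balls in $\R^3$.
\end{theorem}

\begin{remark}
Several spheres must be allowed, since black holes may be far apart. The theorem is stated with the energy, so it gives the mass for data in their rest frame. We do not treat the `when' part of the conjecture, which requires a local notion of mass.
\end{remark}

\begin{corollary}\label{c:hoop}
Assume the hypotheses of Theorem \ref{t:main}.
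\begin{enumerate}
\item For each $j$ and each point $p\in S_j$, the sphere $S_j$ is swept out by loops based at $p$ of length at most $2\cdot10^9E$. In particular, its Birkhoff invariant obeys this bound.
\item If $M$ is the complement of a bounded open set in $\R^3$ and $g\geq\delta$, then each component of $\partial M$ has Euclidean diameter at most $10^7E$.
\end{enumerate}
\end{corollary}

The second statement applies to any weakly trapped surface bounding a region in conformally flat maximal data on $\R^3$, because the conformal factor is then superharmonic. It shows that a sufficiently long spindle of given energy is never surrounded by a connected apparent horizon, whatever its shape or motion.

The constant in Theorem \ref{t:main} is far from optimal. In the time symmetric case, a different way of confining the same type of surface gives a constant of the expected size.

\begin{theorem}\label{t:sym}
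Let $(M,g)$ be asymptotically flat of order $q=1$, with $R_g\geq0$ and mass $m$. Assume that $\partial M$ is connected and minimal, and that $M$ contains no other closed immersed minimal surface. Then for every $0<h<\frac{2}{3\sqrt3\, m}$, the boundary is enclosed by a stable embedded sphere $S$ of constant mean curvature $h$, with
\begin{equation}
\diam(S)\leq\frac{4\pi}{3h},\qquad\qquad |S|\leq\frac{16\pi}{3h^2}.
\end{equation}
In particular, for any $\varepsilon>0$ one may achieve $2\diam(S)\leq\sqrt3\cdot4\pi m+\varepsilon$.
\end{theorem}

For a round sphere, $2\diam(S)$ is the circumference. The range of $h$ cannot be enlarged. Indeed, $\frac{2}{3\sqrt3\,m}$ is the largest mean curvature of a symmetric sphere in the Schwarzschild manifold, and the maximum principle applies at an innermost point of $S$. This value is attained on the photon sphere, which also appears in the area bound of Shiromizu-Tomikawa-Izumi-Yoshino \cite{STIY}.

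The idea that we take from \cite{ABKK} is the following. After a Jang deformation, the energy controls the Hessian of harmonic coordinates, and the capacity argument of Dong-Song \cite{DS} then shows, with no smallness assumption, that the geometry is nearly Euclidean outside of a set with boundary area $O(E^2)$. In \cite{ABKK} the boundary of this set is the desired surface. It cannot serve here, since nothing prevents it from having long thin tentacles. We use it instead as a competitor in a variational problem, whose solution has mean curvature of order $1/E$ and is free to cut across the tentacles.

The paper is organized as follows. In Section \ref{s:jang} we solve the Jang equation, and absorb the divergence term in its scalar curvature into a weight function. Section \ref{s:iso} uses harmonic coordinates to control the metric and the weight simultaneously, which leads to a weighted isoperimetric inequality. In Section \ref{s:bubble} we study weighted $\mu$-bubbles, in the sense of Gromov \cite{Gromov} and Chodosh-Li \cite{CL}, subject to a volume constraint. (Zhu \cite{Zhu} has used $\mu$-bubbles to compare mass with area.) The main results are proved in Section \ref{s:proof}, and two technical lemmas are placed in the appendix.

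\section{The Weighted Exterior Region}\label{s:jang}

The purpose of this section is to replace the initial data by a Riemannian manifold with a weight, without shrinking lengths and almost without increasing the energy. We decrease $q$ if necessary so that $q<1$, and write $\sigma$ for a positive exponent whose value is unimportant.

\begin{proposition}\label{p:ext}
Assume the hypotheses of Theorem \ref{t:main}, and let $\varepsilon>0$. There exist a Riemannian manifold $(N,\bar g)$ with nonempty compact boundary, and a smooth function $\phi>0$ on $N$ tending to $1$ at infinity, with the following properties.
\begin{enumerate}
\item The interior of $N$ is an open subset of the interior of $M$ which contains the end, and $\bar g\geq g$ there.
\item $2\Delta_{\bar g}\phi\leq R_{\bar g}\phi$.
\item The metric $\hat g=\phi\bar g$ is asymptotically flat with integrable scalar curvature, and its mass satisfies $\hat m\leq E+\varepsilon$.
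\item $(N,\hat g)$ is an exterior region: its boundary is minimal, it contains no other closed minimal surface, and it is diffeomorphic to $\R^3$ minus finitely many open balls with disjoint closures.
\end{enumerate}
\end{proposition}

We first make all of the inequalities in the hypotheses strict. A conformal change of this type was used by Jaracz \cite{Jaracz}. Fix a smooth function $\varrho>0$ on $M$ which equals $r^{-2-2q}$ near infinity.

\begin{lemma}\label{l:strict}
There are asymptotically flat data $(g',k')$ on $M$ with $g'\geq g$ and with energy arbitrarily close to $E$, such that $\mu'-|J'|_{g'}\geq c\varrho$ for some $c>0$, and such that $\theta'_+<0$ or $\theta'_-<0$ on each boundary component.
\end{lemma}

\begin{proof}
Solve $\Delta w=-\varrho$ with $\partial_\nu w=-1$ on $\partial M$ and $w=O(r^{-1})$. The maximum principle gives $w>0$. Since $|k|^2/\varrho$ is bounded, we may pick $\Lambda>0$ with $|k|^2\leq2\Lambda\varrho$. Then $v=1-e^{-\Lambda w}>0$ satisfies $\partial_\nu v<0$ and
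\[
\Delta v+|k||\nabla v|=\Lambda e^{-\Lambda w}\left(-\varrho-\Lambda|\nabla w|^2+|k||\nabla w|\right)\leq-\tfrac12\Lambda e^{-\Lambda w}\varrho .
\]
For $s>0$ put $u=1+sv$ and $(g',k')=(u^4g,u^2k)$. The conformal transformation laws read
\[
8\pi u^4\mu'=8\pi\mu-\frac{4\Delta u}{u},\qquad 8\pi u^2J'=8\pi J+\frac{4k(\nabla u,\cdot)}{u},\qquad u^2\theta_\pm'=\theta_\pm+\frac{4\partial_\nu u}{u}.
\]
Hence $8\pi u^4(\mu'-|J'|_{g'})\geq-4u^{-1}(\Delta u+|k||\nabla u|)$, and the strict inequalities follow. The decay \eqref{af} is preserved, and the energy changes by $O(s)$.
\end{proof}

It is enough to prove Proposition \ref{p:ext} for $(g',k')$, and so the primes will be dropped. Consider the Jang operator
\begin{equation}
\mathcal{J}(f)=\left(g^{ij}-\frac{f^if^j}{1+|\nabla f|^2}\right)\left(\frac{\nabla_{ij}f}{\sqrt{1+|\nabla f|^2}}-k_{ij}\right).
\end{equation}
We use the existence theory of Schoen-Yau \cite[Proposition 4 and Corollary 2]{SY81}, see \cite{Eichmair} for the decay \eqref{af} and \cite{AEM} for a survey. It applies to asymptotically flat data without boundary, requires no energy condition, and states the following. For small $\tau>0$ there is a solution of $\mathcal{J}(f_\tau)=\tau f_\tau$ which tends to zero at infinity, and $\tau|f_\tau|\leq\sup|\Tr_gk|$. Along a sequence $\tau\to0$, these functions converge locally smoothly, on a connected open set $\overline{M}$ containing the end, to a solution of $\mathcal{J}(f)=0$ with $f=O(r^{-\sigma})$. The metric $\bar g=g+df^2$ on $\overline{M}$ is complete. Besides the asymptotically flat end, it has finitely many ends $\Sigma_l\times[0,\infty)$ with $\Sigma_l$ a closed surface, along which $\bar g$ converges smoothly to a product metric $\gamma_l+dt^2$. Furthermore, by \cite[(2.25)]{SY81},
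\begin{equation}\label{SY}
R_{\bar g}\geq\rho+2|X|_{\bar g}^2-2\dv_{\bar g}X,\qquad\qquad\rho:=16\pi(\mu-|J|_g),
\end{equation}
for a smooth vector field $X$ which is $o(r^{-2})$ in the asymptotically flat end.

We apply this after filling in the boundary of $M$. By Lemma \ref{l:barrier}, the filling may be chosen so that $|f_\tau|\to\infty$ on $\partial M$. Then $\overline{M}$ lies in the interior of $M$ and has at least one cylindrical end. In particular $\rho>0$ on $\overline{M}$, and $\rho\geq\rho_0>0$ on the cylindrical ends. Since $df^2=O(r^{-2-2\sigma})$, the energy of $\bar g$ is $E$ and $R_{\bar g}=O(r^{-2-2q})$. It follows from Lemma \ref{l:strict} that
\begin{equation}\label{Rrho}
|R_{\bar g}|\leq C\rho\quad\text{ on }\overline{M}.
\end{equation}

\begin{lemma}\label{l:weight}
Let $L=-2\Delta_{\bar g}+R_{\bar g}$. For each $\varepsilon>0$ there is a smooth function $\phi>0$ on $\overline{M}$ with $L\phi\geq0$, and a constant $\kappa>0$, such that the following hold. Far out in the asymptotically flat end, $L\phi=0$ and $\phi=1+b/r+O(r^{-1-\sigma})$ with $b\leq\varepsilon$. Along each cylindrical end, $|\nabla\log\phi|$ is bounded and $\partial_t\log\phi\to\kappa$.
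\end{lemma}

\begin{proof}
All quantities refer to $\bar g$. Let $\chi\geq0$ be a smooth function supported in the asymptotically flat end and equal to $1$ near infinity. For $\zeta\in\R\chi+C_c^\infty(\overline{M})$, integration by parts in \eqref{SY} gives
\begin{equation}\label{Q}
Q(\zeta):=\int\left(2|\nabla\zeta|^2+R\zeta^2\right)\geq\int\left(2|\nabla\zeta+\zeta X|^2+\rho\zeta^2\right)\geq\int\rho\zeta^2 .
\end{equation}
Together with \eqref{Rrho}, this shows that $Q(\zeta)$ is comparable to $\int(|\nabla\zeta|^2+\rho\zeta^2)$. Let $\mathcal{H}$ be the completion of $C_c^\infty(\overline{M})$ in this norm, and let $\phi_0$ be the unique minimizer of $Q$ on $\chi+\mathcal{H}$. Then $L\phi_0=0$. As $|\phi_0|$ is also a minimizer, the strong maximum principle yields $\phi_0>0$. In the same way, for any nonnegative $\omega\in C_c^\infty(\overline{M})$ there is a nonnegative $\psi\in\mathcal{H}$ with $L\psi=\omega$.

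Both $\phi_0$ and $\psi$ are square integrable on the cylindrical ends, so by elliptic estimates they tend to zero there along with their gradients. In the asymptotically flat end we have the standard expansions $\phi_0=1+b_0/r+O(r^{-1-\sigma})$ and $\psi=b_1/r+O(r^{-1-\sigma})$. Integrating $\phi_0L\phi_0=0$ by parts produces $-8\pi b_0=Q(\phi_0)\geq0$, and hence $b_0\leq0$.

Next, test \eqref{Q} with the product of a function on $\Sigma_l$ and a slowly varying cut-off function of $t$, translated to infinity. This shows that the first eigenvalue $\lambda_l$ of $-2\Delta_{\gamma_l}+R_{\gamma_l}$ is at least $\rho_0$. Let $\xi_l>0$ be its eigenfunction, and fix $\kappa>0$ with $2\kappa^2<\rho_0$. Then
\[
L(\xi_le^{\kappa t})=(\lambda_l-2\kappa^2+o(1))\xi_le^{\kappa t}>0\qquad\text{ for large }t.
\]
Let $\xi\geq0$ be a smooth function supported in the cylindrical ends, which agrees with $\xi_le^{\kappa t}$ for large $t$. Choose $\omega$ so that $\omega+L\xi\geq0$ everywhere. For sufficiently small $s>0$, the function $\phi=\phi_0+s(\psi+\xi)$ has all of the stated properties.
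\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ext}]
Let $\phi$ be given by Lemma \ref{l:weight}, and set $\hat g=\phi\bar g$. This metric has mass $E+b/2$, and its scalar curvature is
\begin{equation}\label{Rhat}
R_{\hat g}=\phi^{-2}L\phi+\tfrac32|\nabla\log\phi|_{\hat g}^2\geq\tfrac32|\nabla\log\phi|_{\hat g}^2 ,
\end{equation}
which is integrable in the asymptotically flat end. The $\hat g$-mean curvature of a cross-section $\Sigma_l\times\{t\}$, for the normal pointing towards that end, is $\phi^{-1/2}(-\kappa+o(1))<0$. Large coordinate spheres are mean convex. Minimizing area between these barriers, we find a closed minimal surface separating the cylindrical ends from infinity. By \cite[Lemma 4.1]{HI}, the part of $\overline{M}$ outside of this surface contains an exterior region $N$ with the properties listed in (4), where $N$ is understood as the metric completion of its interior. Statements (1)--(3) hold by construction.
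\end{proof}

\section{Energy, Harmonic Functions, and an Isoperimetric Inequality}\label{s:iso}

We now show that outside of a set whose boundary has area $O(\hat m^2)$, the weighted manifold of Proposition \ref{p:ext} satisfies an isoperimetric inequality with a universal constant. In this section all quantities refer to $\hat g$. For $D\subset N$, let $P(D)$ denote its perimeter in the interior of $N$, so that $\partial N$ is not counted, and define the weighted volume
\begin{equation}
V(D)=\int_D\phi^{-1/2}\,dV_{\hat g}.
\end{equation}

\begin{theorem}\label{t:iso}
We have $\hat m>0$. Moreover, with $a=2.5\cdot10^5\,\hat m$, there is a compact set $Z\subset N$ containing a neighborhood of $\partial N$, such that $P(Z)\leq a^2$ and
\begin{equation}\label{iso}
V(D)^{2/3}\leq P(D)
\end{equation}
for every bounded set $D\subset N\setminus Z$ of finite perimeter.
\end{theorem}

The argument is that of \cite[Section 3]{DS} and \cite[Section 4]{ABKK}. We incorporate the weight, and replace the symmetrization used there by a Sobolev inequality. Related excision results in higher dimensions are due to Wang-Zhang \cite{WZ}.

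Let $u^1,u^2,u^3$ be the harmonic functions on $N$ which satisfy the Neumann condition on $\partial N$ and are asymptotic to the coordinate functions. The mass inequality of Bray-Kazaras-Khuri-Stern \cite[Theorem 1.2]{BKKS} for exterior regions states that
\begin{equation}\label{BKKS}
\int_N\left(\frac{|\nabla^2u^i|^2}{|\nabla u^i|}+R_{\hat g}|\nabla u^i|\right)\leq16\pi\hat m,\qquad i=1,2,3.
\end{equation}
Write $U=(u^1,u^2,u^3)$ and $G=\left(\langle\nabla u^i,\nabla u^j\rangle\right)_{i,j}$, and set
\begin{equation}
F=\left(|G-I|^2+(\log\phi)^2\right)^{1/2},\qquad\qquad\mathcal{G}=\{F<\tfrac12\}.
\end{equation}
The function $F$ is smooth where it is positive, and tends to zero at infinity. On $\partial N$ the three gradients are tangential, so $G$ is singular and $F\geq1$. On $\mathcal{G}$ the eigenvalues of $G$ lie in $(\frac12,\frac32)$, and in particular $U$ is a local diffeomorphism there.

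\begin{lemma}\label{l:energy}
It holds that $\int_{\mathcal{G}}|\nabla F|^2\leq384\pi\hat m$.
\end{lemma}

\begin{proof}
We have $|\nabla F|^2\leq|\nabla G|^2+|\nabla\log\phi|^2$ almost everywhere. On $\mathcal{G}$,
\[
|\nabla G|^2\leq4\sum_{i,j}|\nabla^2u^i(\nabla u^j,\cdot)|^2\leq6\sum_i|\nabla^2u^i|^2\leq8\sum_i\frac{|\nabla^2u^i|^2}{|\nabla u^i|},
\]
while \eqref{Rhat} gives $|\nabla\log\phi|^2\leq\frac23R_{\hat g}\leq R_{\hat g}|\nabla u^1|$. Now add the three inequalities \eqref{BKKS} and multiply by $8$.
\end{proof}

\begin{lemma}\label{l:sobolev}
Every Lipschitz function $\zeta\geq0$ with compact support in $\mathcal{G}$ satisfies
\begin{equation}
\|\zeta\|_{L^{3/2}}\leq\tfrac23\|\nabla\zeta\|_{L^1},\qquad\qquad\|\zeta\|_{L^6}\leq3\|\nabla\zeta\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Define $\zeta_*(y)=\sum_{x\in U^{-1}(y)}\zeta(x)$. A partition of unity shows that $\zeta_*$ is a compactly supported Lipschitz function on $\R^3$. On $\mathcal{G}$, the Jacobian of $U$ is at least $2^{-3/2}$, and the product of any two singular values of $dU$ is at most $\frac32$. Since $\sum\zeta(x)^{3/2}\leq(\sum\zeta(x))^{3/2}$, the area formula yields
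\[
2^{-3/2}\int_N\zeta^{3/2}\leq\int_{\R^3}\zeta_*^{3/2},\qquad\qquad\int_{\R^3}|\nabla\zeta_*|\leq\frac32\int_N|\nabla\zeta| .
\]
The Euclidean inequality $\|\zeta_*\|_{L^{3/2}}\leq(36\pi)^{-1/3}\|\nabla\zeta_*\|_{L^1}$ then gives the first claim, because $3(36\pi)^{-1/3}<\frac23$. Applying it to $\zeta^4$ we find $\|\zeta\|_{L^6}^4\leq\frac83\|\zeta\|_{L^6}^3\|\nabla\zeta\|_{L^2}$, which implies the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iso}]
As $N$ is connected, $F$ takes every value in $(0,1)$. Thus $\hat m>0$ by Lemma \ref{l:energy}. Let $\eta(s)=\max\{0,1-5|s-\frac14|\}$. The function $\zeta=\eta(F)$ has compact support in $\mathcal{G}$, and $\|\nabla\zeta\|_{L^2}^2\leq25\cdot384\pi\hat m\leq3.1\cdot10^4\,\hat m$. The coarea formula and Lemma \ref{l:sobolev} give
\[
\int\eta(s)^3|\eta'(s)|\,|F^{-1}(s)|\,ds=\int_N\zeta^3|\nabla\zeta|\leq\|\zeta\|_{L^6}^3\|\nabla\zeta\|_{L^2}\leq27\|\nabla\zeta\|_{L^2}^4 .
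\]
Since $\int\eta^3|\eta'|\,ds=\frac12$, there is a regular value $s_0\in(\frac1{20},\frac9{20})$ with
\[
|F^{-1}(s_0)|\leq54\,(3.1\cdot10^4\,\hat m)^2\leq a^2 .
\]
Set $Z=\{F\geq s_0\}$. A bounded set $D\subset N\setminus Z$ has compact closure in $\mathcal{G}$, so we may approximate its indicator function in Lemma \ref{l:sobolev}. As $\phi^{-1/2}\leq e^{1/4}$ on $\mathcal{G}$, this gives $V(D)^{2/3}\leq\frac23e^{1/6}P(D)\leq P(D)$.
\end{proof}

\section{Spheres of Prescribed Weighted Mean Curvature}\label{s:bubble}

This section treats the variational problem that produces the spheres. We continue with $(N,\bar g,\phi)$ and the notation $P$, $V$. In terms of $\bar g$, these are simply the perimeter and volume with density $\phi$. For a constant $h>0$ consider
\begin{equation}
\A_h(\Omega)=P(\Omega)-hV(\Omega).
\end{equation}
This functional is not bounded below, so a constraint will be needed. We refer to \cite{Maggi} for the standard theory of sets of finite perimeter.

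Let $d$ be the $\hat g$-distance to $\partial N$, and $C_s=\{d<s\}$. Since $\partial N$ is minimal, for small $\epsilon>0$ the function $d$ is smooth on $\overline{C}_{2\epsilon}$ and satisfies $\Delta_{\hat g}d<h\phi^{-1/2}$ there. Fix such an $\epsilon$, and call a set \textit{admissible} if it is bounded, has finite perimeter, and contains $C_\epsilon$. For admissible $\Omega$, the divergence theorem applied to $\nabla d$ on $C_{2\epsilon}\setminus\Omega$ shows that
\begin{equation}\label{collar}
\A_h(\Omega\cup C_{2\epsilon})\leq\A_h(\Omega),
\end{equation}
with strict inequality unless $\Omega$ contains $C_{2\epsilon}$ up to a null set.

\begin{lemma}\label{l:exist}
Let $Z\supset C_{2\epsilon}$ be compact, and suppose that $V(D)^{2/3}\leq cP(D)$ for all bounded $D\subset N\setminus Z$. If $\Lambda>0$ satisfies $ch\Lambda^{1/3}\leq\frac12$, then $\A_h$ attains its minimum among admissible sets with $V(\Omega\setminus Z)\leq\Lambda$. Any minimizer contains $C_{2\epsilon}$. If a minimizer has $V(\Omega\setminus Z)<\Lambda$, then its boundary in the interior of $N$ is a smooth closed embedded surface, and is a stable critical point of $\A_h$.
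\end{lemma}

\begin{proof}
Let $B_r$ be the region inside the coordinate sphere $S_r$, and choose $r_0$ with $Z\subset B_{r_0}$. We claim that there is $r_1$ such that every competitor $\Omega$ satisfies $\A_h(\Omega\cap B_r)\leq\A_h(\Omega)$ for some $r\in[r_0,r_1]$. Put $v(r)=V(\Omega\setminus B_r)\leq\Lambda$ and $s(r)=|\Omega\cap S_r|$. By the coarea formula, $s\leq-Cv'$ almost everywhere. If the claim fails for $\Omega$, then for almost every $r\in[r_0,r_1]$ we have $v(r)>0$, and the perimeter of $\Omega$ outside $B_r$ is less than $s+hv$. Therefore
\[
v^{2/3}\leq cP(\Omega\setminus B_r)\leq c(2s+hv)\leq2cs+\tfrac12v^{2/3},
\]
and so $(v^{1/3})'\leq-(12cC)^{-1}$. This is impossible once $r_1-r_0>12cC\Lambda^{1/3}$.

Thus a minimizing sequence may be taken inside $B_{r_1}$. Its perimeters are bounded, and compactness together with lower semicontinuity provides a minimizer. This set contains $C_{2\epsilon}$ by \eqref{collar}. If the volume constraint is not saturated, then all small perturbations of the boundary are permitted. The last assertion then follows from the regularity theory for sets of prescribed mean curvature in dimension three.
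\end{proof}

The next result bounds the size of the solution. What matters is that the estimate is for the metric $\bar g$ and does not involve $\phi$, over which we have no control inside $Z$.

\begin{lemma}\label{l:size}
Let $S$ be a component of a smooth closed stable critical surface for $\A_h$. Then $S$ is a sphere, and in the metric induced by $\bar g$
\begin{equation}
\diam(S)\leq\frac{3\pi}{2h},\qquad\qquad|S|\leq\frac{6\pi}{h^2}.
\end{equation}
If $\phi\equiv1$, then $\diam(S)\leq\frac{4\pi}{3h}$ and $|S|\leq\frac{16\pi}{3h^2}$.
\end{lemma}

\begin{proof}
We work with $\bar g$, and write $w=\log\phi$. Let $\nu$, $A$, and $K$ be the outer normal, second fundamental form, and Gauss curvature of $S$. The first variation gives $H+\partial_\nu w=h$, and stability means that
\begin{equation}\label{stab}
\int_Se^w\left(|\nabla_S\zeta|^2+\left(\nabla^2w(\nu,\nu)-|A|^2-\Ric(\nu,\nu)\right)\zeta^2\right)\geq0\qquad\text{ for }\zeta\in C^\infty(S).
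\end{equation}
The Gauss equation and the inequality $|A|^2\geq\frac12H^2$ imply
\[
|A|^2+\Ric(\nu,\nu)=\tfrac12\left(R-2K+|A|^2+H^2\right)\geq\tfrac12R-K+\tfrac34H^2 .
\]
Moreover, Proposition \ref{p:ext} (2) says that $\Delta w\leq\frac12R-|\nabla w|^2$, whence
\[
\nabla^2w(\nu,\nu)=\Delta w-\Delta_Sw-H\partial_\nu w\leq\tfrac12R-|\nabla_Sw|^2-(\partial_\nu w)^2-\Delta_Sw-H\partial_\nu w .
\]
Finally, substituting $H=h-\partial_\nu w$ we find
\[
\tfrac34H^2+H\partial_\nu w+(\partial_\nu w)^2=\tfrac23h^2+\tfrac34\left(\partial_\nu w-\tfrac h3\right)^2\geq\tfrac23h^2 .
\]
The coefficient of $\zeta^2$ in \eqref{stab} is thus at most $K-\frac23h^2-|\nabla_Sw|^2-\Delta_Sw$. Take $\zeta=e^{-w/2}\psi$ and integrate by parts to obtain
\begin{align*}
0&\leq\int_S\left(|\nabla_S\psi|^2+\psi\langle\nabla_S\psi,\nabla_Sw\rangle-\tfrac34\psi^2|\nabla_Sw|^2+(K-\tfrac23h^2)\psi^2\right)\\
&\leq\int_S\left(\tfrac43|\nabla_S\psi|^2+(K-\tfrac23h^2)\psi^2\right).
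\end{align*}
Lemma \ref{l:diam} now applies with $\beta=\frac43$ and $\lambda=\frac23h^2$. When $\phi\equiv1$ we have $R\geq0$ and $H=h$, so that \eqref{stab} allows us to take $\beta=1$ and $\lambda=\frac34h^2$.
\end{proof}

\section{Proof of the Main Theorems}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Given $\varepsilon>0$, let $(N,\bar g,\phi)$ be as in Proposition \ref{p:ext}, and let $Z$ and $a$ be as in Theorem \ref{t:iso}. Set
\[
h=\frac{1}{8a},\qquad\qquad\Lambda=8a^3,
\]
and take the collar so thin that $C_{2\epsilon}\subset Z$. Since $h\Lambda^{1/3}=\frac14$, Lemma \ref{l:exist} applies with $c=1$ and yields a minimizer $\Omega$. The set $Z$ is itself a competitor. From $\A_h(\Omega)\leq\A_h(Z)$ we get
\[
P(\Omega)\leq P(Z)+hV(\Omega\setminus Z)\leq a^2+h\Lambda=2a^2 .
\]
Note that the volume of $Z$, which is not controlled, has dropped out. Now \eqref{iso} shows that
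\[
V(\Omega\setminus Z)\leq\left(P(\Omega)+P(Z)\right)^{3/2}\leq3^{3/2}a^3<\Lambda .
\]
The constraint is therefore not saturated, and by Lemmas \ref{l:exist} and \ref{l:size} the boundary of $\Omega$ in the interior of $N$ consists of spheres.

Let $Y$ be the unbounded component of $N\setminus\overline\Omega$, and let $S_j$ be the components of its boundary. The closure of $Y$ avoids $\partial N$, so it is a closed subset of $M$ which lies in the interior and has boundary $\cup_jS_j$. Hence these spheres enclose $\partial M$. Since $N$ embeds in $\R^3$, Alexander's theorem shows that $Y$ is the complement of finitely many balls. Using $g\leq\bar g$, $h^{-1}=2\cdot10^6\,\hat m$, and $0<\hat m\leq E+\varepsilon$, we conclude from Lemma \ref{l:size} that
\begin{equation}\label{final}
\diam_g(S_j)\leq3\pi\cdot10^6(E+\varepsilon),\qquad\qquad|S_j|_g\leq24\pi\cdot10^{12}(E+\varepsilon)^2 .
\end{equation}

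It remains to remove $\varepsilon$. There is $d_0>0$, depending only on $(M,g)$, such that any set of diameter less than $d_0$ lies in a contractible subset of $M$. On the other hand, $\cup_jS_j$ is homologous to a large coordinate sphere, and this class is nonzero because it has intersection number one with a path from $\partial M$ to infinity. Thus some $S_j$ has diameter at least $d_0$. As $\varepsilon$ was arbitrary, \eqref{final} forces $E>0$. Since $3\pi<10$ and $24\pi<100$, the theorem follows upon choosing $\varepsilon$ small relative to $E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:hoop}]
Liokumovich-Nabutovsky-Rotman \cite{LNR} proved that a Riemannian 2-sphere of diameter $d$ and area $A$ can be swept out by loops, based at any prescribed point, of length at most $200\,d\max\{1,\log(\sqrt A/d)\}$. This number does not exceed $200\max\{d,\sqrt A\}$, which gives (1). In the setting of (2), each component of $\partial M$ lies inside one of the spheres $S_j\subset\R^3$, and hence in its convex hull. The Euclidean diameter of this hull is at most $\diam_g(S_j)$, because $g\geq\delta$.
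\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sym}]
By \cite[Lemma 4.1]{HI}, $M$ is diffeomorphic to the exterior of a ball. We use Section \ref{s:bubble} with $N=M$ and $\phi\equiv1$. Since $M$ is bi-Lipschitz to a Euclidean exterior domain, there is a constant $c$, depending on $g$, with $V(D)^{2/3}\leq cP(D)$ for all bounded $D$. The function
\[
\mathfrak{m}(A)=\sqrt{\frac{A}{16\pi}}\left(1-\frac{h^2A}{16\pi}\right)
\]
takes the value $\frac{2}{3\sqrt3\,h}>m$ at $A_*=\frac{16\pi}{3h^2}$. Choose $\Lambda>0$ so small that $ch\Lambda^{1/3}\leq\frac12$, and that $\mathfrak{m}>m$ on $[A_*-h\Lambda,A_*]\subset(0,\infty)$. The Riemannian Penrose inequality \cite{HI} gives $|\partial M|\leq16\pi m^2<A_*$, so we may assume $P(C_{2\epsilon})<A_*$. The plan is to enlarge the collar by volume $\Lambda$ at a time, and to show that the Hawking mass stops this process.

Say that an admissible set $\Omega\supset C_{2\epsilon}$ is \textit{inward minimizing} if $\A_h(\Omega)\leq\A_h(\Omega')$ for every admissible $\Omega'\subset\Omega$. By \eqref{collar}, $C_{2\epsilon}$ has this property. Given such an $\Omega$, let $\Omega^*$ be a set of least perimeter among the bounded sets containing $\Omega$. It exists because large coordinate spheres are mean convex. For admissible $\Omega'\subset\Omega^*$ we have
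\begin{equation}\label{hull}
P(\Omega^*)\leq P(\Omega'\cup\Omega)\leq P(\Omega')+P(\Omega)-P(\Omega'\cap\Omega)\leq P(\Omega')+hV(\Omega\setminus\Omega').
\end{equation}
Hence $\Omega^*$ is inward minimizing, and it also minimizes perimeter from the outside. Its boundary is therefore $C^{1,\alpha}$ with weak mean curvature $0\leq H\leq h$, and so is of class $W^{2,2}$. We claim that
\begin{equation}\label{hawking}
\mathfrak{m}(P(\Omega^*))\leq m\qquad\text{ whenever }\Omega^*\text{ is connected}.
\end{equation}
To see this, approximate $\Omega^*$ from outside by smooth connected domains $D_n$ whose boundaries converge in $C^1\cap W^{2,2}$, and let $\Sigma_n$ be the boundary of the strictly minimizing hull of $D_n$. The hull and its complement are connected and $M$ is simply connected, so $\Sigma_n$ is connected. Huisken-Ilmanen \cite[Sections 1, 4, 5, 7]{HI} show that $\Sigma_n$ is $C^{1,1}$, that $\int_{\Sigma_n}H^2\leq\int_{\partial D_n}H^2$, and that
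\[
\sqrt{\frac{|\Sigma_n|}{16\pi}}\left(1-\frac1{16\pi}\int_{\Sigma_n}H^2\right)\leq m .
\]
As $P(\Omega^*)\leq|\Sigma_n|\leq P(D_n)\to P(\Omega^*)$, we obtain \eqref{hawking} in the limit.

Start with $\Omega_0=(C_{2\epsilon})^*$, which is connected and has $P(\Omega_0)<A_*$. Suppose that a connected inward minimizing set $\Omega_j$ of this form has been constructed. Let $\Omega$ be the minimizer given by Lemma \ref{l:exist} with $Z=\overline\Omega_j$. Since
\[
\A_h(\Omega\cup\Omega_j)\leq\A_h(\Omega)+\A_h(\Omega_j)-\A_h(\Omega\cap\Omega_j)\leq\A_h(\Omega),
\]
we may assume that $\Omega\supset\Omega_j$. Subsets of $\Omega$ obey the volume constraint, so $\Omega$ is inward minimizing. If $V(\Omega\setminus\Omega_j)<\Lambda$, then by Lemmas \ref{l:exist} and \ref{l:size} its boundary consists of stable spheres with $H=h$ satisfying the desired bounds. One of them encloses the connected surface $\partial M$, and we are done.

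Otherwise set $\Omega_{j+1}=\Omega^*$. Comparing $\Omega$ with $\Omega_j$ gives
\begin{equation}\label{steps}
P(\Omega_{j+1})\leq P(\Omega)\leq P(\Omega_j)+h\Lambda,\qquad\qquad V(\Omega_{j+1})\geq V(\Omega_j)+\Lambda .
\end{equation}
Furthermore $\Omega_{j+1}$ is connected. Indeed, suppose that $D$ is a component disjoint from $\Omega_j$, and let $v=V(D\cap\Omega)\leq\Lambda$. Taking $\Omega'=\Omega_{j+1}\setminus D$ in \eqref{hull} yields $P(D)\leq hv$. Then $v^{2/3}\leq cP(D)\leq\frac12v^{2/3}$, so $v=0$ and $P(D)=0$, which is absurd.

If the process never stopped, then $V(\Omega_j)\to\infty$ and consequently $P(\Omega_j)\to\infty$. By \eqref{steps}, some $P(\Omega_j)$ would lie in $[A_*-h\Lambda,A_*]$, in contradiction with \eqref{hawking}. The final assertion of the theorem follows by letting $h$ approach $\frac{2}{3\sqrt3\,m}$.
\end{proof}

\appendix

\section{Companion to Sections \ref{s:jang} and \ref{s:bubble}}

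We include proofs of two facts that were used above. Both follow known arguments. The first is a version of the barrier construction of Andersson-Metzger \cite{AM}, allowing for boundary components of both types.

\begin{lemma}\label{l:barrier}
Suppose that each component of $\partial M$ satisfies $\theta_+<0$ or $\theta_-<0$. Then $(M,g,k)$ extends to asymptotically flat data without boundary, not subject to any energy condition, for which the solutions of $\mathcal{J}(f_\tau)=\tau f_\tau$ satisfy $|f_\tau|\to\infty$ on $\partial M$ as $\tau\to0$.
\end{lemma}

\begin{proof}
Attach a handlebody along each boundary component, and extend $g$ and $k$ smoothly. In view of the symmetry $(f,k)\mapsto(-f,-k)$, it suffices to treat a component $\Sigma$ with $\theta_+<0$. Let $s$ be the signed distance to $\Sigma$, positive in $M$. Choose $\ell,c>0$ so that the level sets $\Sigma_s$ are smooth and have $\theta_+\leq-3c$ for $|s|\leq\ell$. Next subtract from $k$ a nonnegative multiple of $g$ which is supported in the handlebody. This preserves the bound on $\theta_+$, and lets us arrange that
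\[
k\leq-\Lambda g\quad\text{ on }\{s\leq-\ell/2\},\qquad\qquad2\Lambda=\frac4\ell+\sup_{|s|\leq\ell}|H_{\Sigma_s}|+3c .
\]
Do this for all boundary components. For a function $b=b(s)$ and $W=(1+b'^2)^{1/2}$, we have
\[
\mathcal{J}(b)=\frac{b''}{W^3}+\frac{b'}{W}H_{\Sigma_s}-\Tr_{\Sigma_s}k-\frac{k(\partial_s,\partial_s)}{W^2}.
\]

Pick a smooth function $\eta$ on $[-\ell/2,\ell]$ with $\eta'<0$, $\eta(-\ell/2)=c$, $\eta(0)>0$, and $\eta(\ell)<-\sup|\Tr_gk|$. Let $b=\eta/\tau$ on this interval. To the left of $-\ell/2$, continue the graph of $b$ by a tangent concave circular arc of radius $\ell/4$ until it becomes horizontal, and extend $b$ as a constant over the rest of the handlebody. Then $b$ is $C^1$ and piecewise smooth, and $\tau b\leq c+\tau\ell/4$. On $[-\ell/2,\ell]$ we have $\mathcal{J}(b)\to-\theta_+\geq3c$ uniformly as $\tau\to0$, while on $\{s\leq-\ell/2\}$ the choice of $\Lambda$ gives $\mathcal{J}(b)\geq3c$. Thus $\mathcal{J}(b)>\tau b$ for small $\tau$. Also $b<f_\tau$ on $\Sigma_\ell$, since $\tau|f_\tau|\leq\sup|\Tr_gk|$.

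At a positive interior maximum of $b-f_\tau$ we would have $\mathcal{J}(b)\leq\mathcal{J}(f_\tau)=\tau f_\tau<\tau b$, using one-sided second derivatives at the junctions. This is a contradiction. Hence $f_\tau\geq\eta(0)/\tau$ on $\Sigma$.
\end{proof}

The second fact is a spectral Bonnet-Myers theorem, which goes back to Schoen-Yau \cite{SY83} and Shen-Ye \cite{ShenYe}.

\begin{lemma}\label{l:diam}
Let $S$ be a closed connected orientable surface, and let $0<\beta<4$ and $\lambda>0$. If
\[
\int_S\left(\beta|\nabla\psi|^2+K\psi^2\right)\geq\lambda\int_S\psi^2\qquad\text{ for all }\psi\in C^\infty(S),
\]
then $S$ is a sphere with $|S|\leq4\pi/\lambda$ and $\diam(S)\leq2\pi/\sqrt{(4-\beta)\lambda}$.
\end{lemma}

\begin{proof}
The first two conclusions follow from $\psi=1$ and the Gauss-Bonnet theorem. Let $v>0$ be the first eigenfunction of $-\beta\Delta+K$, and put $z=\beta\log v$. Then $\Delta z\leq K-\lambda-\beta^{-1}|\nabla z|^2$. Given two distinct points, join them by a curve that minimizes $\int e^z\,ds$. Parametrize it by the arclength $s\in[0,l]$ of the original metric, and let $n$ and $\kappa$ be its normal and geodesic curvature. The first variation gives $\kappa+\partial_nz=0$, so that $\nabla^2z(n,n)=\Delta z-z''+\kappa^2$. For $\xi$ vanishing at the endpoints, the second variation yields
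\[
0\leq\int_0^le^z\left(\xi'^2+(\nabla^2z(n,n)-K-\kappa^2)\xi^2\right)\leq\int_0^le^z\left(\xi'^2-(\lambda+\beta^{-1}z'^2+z'')\xi^2\right).
\]
Substituting $\xi=e^{-z/2}\psi$ and integrating by parts, we find
\[
\lambda\int_0^l\psi^2\leq\int_0^l\left(\psi'^2+\psi\psi'z'-\left(\tfrac1\beta-\tfrac14\right)\psi^2z'^2\right)\leq\frac{4}{4-\beta}\int_0^l\psi'^2 .
\]
The choice $\psi=\sin(\pi s/l)$ gives the required bound for $l$.
\end{proof}

\end{document}
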